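\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]

\newcommand{\vol}{\mathop{\rm vol}\nolimits}
\newcommand{\area}{\mathop{\rm area}\nolimits}
\newcommand{\hull}{\mathop{\rm hull}\nolimits}
\newcommand{\HH}{{\bf H}}
\newcommand{\bs}{\backslash}

\title{Sharp Bounds for Packings of Large Balls\\ in Hyperbolic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
B\"or\"oczky's upper bound for the density of packings of hyperbolic $n$-space by balls of radius $r$ has a positive limit as $r\to\infty$, while the known general lower bounds decay exponentially in $r$. We close this gap. In dimension three the optimal density tends to B\"or\"oczky's constant $0.85327\ldots$, and in every dimension it is bounded below by a positive number independent of $r$. We also give explicit packings that beat the Gilbert--Varshamov type bound by a factor exponential in $n$ whenever $r\ge\frac12\log n$.
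\end{abstract}

\section{Introduction}

Every packing problem in a 2-point-homogeneous space has two elementary volume bounds: the upper bound of Hamming and the lower bound of Gilbert and Varshamov. Delsarte's method \cite{Del,KL} and its semidefinite extensions \cite{Schr,BV,Mus} narrow the gap between them from above, and the basic question is how far such upper bounds are from the truth. For the Hamming space and the sphere the exponent of Delsarte's bound is now known \cite{OAI,Sal}, but an exponential gap remains.

The same question arises for the density of packings of hyperbolic space $\HH^n$ by balls of radius $r$. B\"or\"oczky's upper bound \cite{Bor} has a positive limit as $r\to\infty$. Cohn and Zhao \cite{CZ} derived from spherical codes an upper bound that is independent of $r$, and they extended linear programming to $\HH^n$ (see also Wackenhuth \cite{Wac}). The Gilbert--Varshamov argument, on the other hand, gives a density of order $e^{-(n-1)r}$. Recently, Gil Fern\'andez, Kim, Liu and Pikhurko \cite{FKLP} gained a factor of order $n(r+\log n)$ over it for large $n$. To our knowledge this is the best general lower bound, and the behavior of the optimal density for large $r$ had been determined only for $n=2$.

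We prove that for $n=3$ the optimal density converges to B\"or\"oczky's constant $0.85327\ldots$ as $r\to\infty$. So no linear or semidefinite bound can improve on his bound in the limit. The proof has two main ingredients. First, we cut a packing of horoballs along a sparse family of hyperplanes and reassemble the pieces around large balls. This gives an almost optimal packing of a region with small boundary. Second, we fill the whole space with copies of this region, using a right-angled tessellation in random position. We also prove that in every fixed dimension the Hamming bound is tight up to a constant factor. All results concern $\HH^n$; we obtain no new bounds for compact spaces.

Section 2 contains the definitions and the known bounds. Section 3 gives a random version of a construction of Scott, and Section 4 gives an estimate for chains of balls. Section 5 turns horoball packings into ball packings. Section 6 deduces the main theorem. Section 7 treats all dimensions.

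\section{The covering and simplex bounds for packings}

Let $\HH^n$ have curvature $-1$ and distance $d$, and let $G$ be its full isometry group. We fix a point $o$ and denote by $B_r$ the closed ball of radius $r$ about $o$. We write $[x,y]$ for a geodesic segment, $N_C(Z)$ for the closed $C$-neighborhood of $Z$, and $\area$ for $(n-1)$-dimensional volume. If $\Lambda\subset G$ is a discrete group and $Y$ is a $\Lambda$-invariant Borel set, then $\vol(\Lambda\bs Y)$ is the volume of the part of $Y$ in a fundamental domain.

An {\em $r$-packing} is a set $P\subset\HH^n$ whose points are at mutual distances at least $2r$. We use the notion of density introduced by Bowen and Radin \cite{BR1,BR2}. A random $r$-packing is {\em invariant} if its law is $G$-invariant. Its {\em density} is the probability that $o$ lies within distance $r$ of $P$. The supremum of these densities is denoted by $\Delta_n(r)$.

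\medskip

\noindent{\em Example 1:} Let $P$ be invariant under a lattice $\Gamma\subset G$, and let $U$ be the union of its balls. Such a packing is called {\em periodic}. If $g\Gamma$ is uniformly distributed in $G/\Gamma$, then $gP$ is an invariant random packing of density $\vol(\Gamma\bs U)/\vol(\Gamma\bs\HH^n)$. The same formula defines the density of a periodic packing of horoballs.

\medskip

\noindent{\em Example 2} (see \cite{Cox}): The tessellation of $\HH^3$ by regular ideal tetrahedra has as its symmetry group the Coxeter simplex group $[3,3,6]$. There is an invariant horoball packing in which the four horoballs at the vertices of each tetrahedron touch one another. They occupy volume $\sqrt3/2$ in the tetrahedron, whose volume is $v=1.01494\ldots\,$. So the density is $\sqrt3/(2v)=0.85327\ldots\,$.

\medskip

Take a maximal packing in a closed hyperbolic manifold of large injectivity radius. The balls of twice the radius cover the manifold. This gives the {\em covering bound}, the analog of the Gilbert--Varshamov bound:
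$$
\Delta_n(r)\ge\frac{\vol B_r}{\vol B_{2r}}. \eqno (1)
$$

Let $d_n(r)$ be the fraction of a regular simplex of edge length $2r$ that is covered by the balls of radius $r$ about its vertices. B\"or\"oczky showed that $d_n(r)$ bounds the density of a ball in its Voronoi cell. By the work of Bowen and Radin this local bound applies to invariant packings.

\begin{theorem}[\cite{Bor,BF,BR1,BR2}]
We have $\Delta_n(r)\le d_n(r)$. The function $d_3(r)$ increases to $\sqrt3/(2v)$ as $r\to\infty$.
\end{theorem}

Example 2 does not by itself give good packings of balls. Almost all the volume of a large ball is near its boundary, so a dense packing needs neighbors all around each ball. But a ball placed inside a horoball comes close to the horosphere only along a region of bounded size.

\section{Scott's construction}

In this section $n=3$ or $4$. Then $\HH^n$ contains a compact right-angled polytope $D$, namely a dodecahedron or a 120-cell. Let $W$ be the group generated by the reflections in its facets. The images of $D$ under $W$ are called {\em chambers}, and the hyperplanes spanned by their facets are called {\em walls}. Two walls that meet are orthogonal.

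For a nonempty set $Z\subset\HH^n$, let $[Z]$ be the union of all segments with endpoints in $Z$. Let $\hull Z$ be the intersection of all closed half-spaces that contain $Z$ and are bounded by walls. The following fact goes back to Scott; see \cite{ALR,Pat} for higher dimensions and quantitative forms.

\begin{theorem}[\cite{Sco}]
There is a constant $C_0$ such that $\hull Z\subset N_{C_0}([Z])$ for every $Z$. If $Z$ has interior points, then $\hull Z$ is a union of chambers and is a fundamental domain for the group generated by the reflections in its facets.
\end{theorem}

\begin{proof}
Let $u$ be a unit tangent vector at a point $y$. Since chambers are compact, the ray in direction $u$ crosses transversally a wall that does not contain $y$. The open half-space beyond this wall contains all points that are far from $y$ in directions close to $u$. This remains true for nearby pairs $(y,u)$, and $W$ acts cocompactly on such pairs. So there are $C_1$ and $\theta>0$ such that, for every $(y,u)$, some wall strictly separates $y$ from all points at distance at least $C_1$ in directions within angle $\theta$ of $u$.

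A segment at distance at least $t$ from $y$ subtends an angle at most $2\arcsin(1/\cosh t)$ at $y$. Hence, if $y$ is far enough from $[Z]$, a wall strictly separates $y$ from $Z$. This proves the first assertion. For the second, $\hull Z$ is a right-angled polyhedron with a locally finite set of facets, so Poincar\'e's theorem on reflection groups applies \cite{Vin}.
\end{proof}

We apply this construction to a set $Z$ in random position. In this way its symmetry group need not be related to $W$.

\begin{theorem}
Let $P$ be a nonempty $r$-packing invariant under a discrete group $\Lambda$, and let $U$ be the union of its balls. Suppose that a $\Lambda$-invariant Borel set $Y$ contains $N_{C_0}([U])$ and that $\vol(\Lambda\bs Y)<\infty$. Then
$$
\Delta_n(r)\ge\frac{\vol(\Lambda\bs U)}{\vol(\Lambda\bs Y)}.
$$
\end{theorem}

\begin{proof}
Let $\nu$ be the right-invariant measure on $\Lambda\bs G$. We normalize it so that $\nu\{g:gx\in X\}=\vol(\Lambda\bs X)$ for every point $x$ and every $\Lambda$-invariant Borel set $X$.

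For $g\in\Lambda\bs G$ put $Y_g=\hull(g^{-1}U)$. Let $W_g$ be generated by the reflections in the facets of $Y_g$, and let $P_g=W_g\,g^{-1}P$. The balls about the points of $g^{-1}P$ lie in the fundamental domain $Y_g$, so $P_g$ is an $r$-packing. For $w\in W$ we have $Y_{gw}=w^{-1}Y_g$ and $P_{gw}=w^{-1}P_g$.

Put ${\cal E}=\{g: D\subset Y_g\}$. If $g\in{\cal E}$, then $gD\subset Y$ by Theorem 3.1. So $\nu({\cal E})\le\vol(\Lambda\bs Y)$. If $g^{-1}U$ meets the interior of $D$, then $g\in{\cal E}$. So Fubini's theorem gives
$$
\int_{\cal E}\frac{\vol(D\cap g^{-1}U)}{\vol D}\,d\nu(g)=\vol(\Lambda\bs U).
$$
Choose $g\in{\cal E}$ at random according to $\nu/\nu({\cal E})$. The expected fraction of $D$ covered by the balls of $P_g$ is then at least $\vol(\Lambda\bs U)/\vol(\Lambda\bs Y)$.

We claim that the law of $P_g$ is $W$-invariant. Let $\sigma$ be the reflection in a facet of $D$. Put $T_\sigma g=g\sigma$ if $\sigma D\subset Y_g$, and $T_\sigma g=g$ otherwise. This is a measure-preserving involution of ${\cal E}$. In the first case $P_{T_\sigma g}=\sigma P_g$ by equivariance. In the second case the wall of $\sigma$ contains a facet of $Y_g$, so $\sigma\in W_g$ and again $P_{T_\sigma g}=P_g=\sigma P_g$. These reflections generate $W$, and the claim follows.

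Therefore the law of $hP_g$ depends only on the coset $hW$. Averaging it over the compact space $G/W$, we get an invariant random packing. Its density is the expected covered fraction of $D$.
\end{proof}

\section{Chains of balls}

We need a form of the local-to-global principle for Gromov hyperbolic spaces (see \cite{CDP}). Put
$$
(x|y)_w=\frac12\big(d(w,x)+d(w,y)-d(x,y)\big).
$$
There is an absolute constant $\kappa>0$ such that every side of a triangle in $\HH^n$ lies within distance $\kappa$ of the other two sides, and
$$
(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\kappa,\qquad d(w,[x,z])\le(x|z)_w+\kappa. \eqno (2)
$$

\begin{theorem}
Let $r\ge6\kappa$ and $m\ge1$, and let $x_0,\ldots,x_m$ be points with $d(x_{i-1},x_i)\ge 2r$. Suppose that for $0<i<m$ the points of $[x_i,x_{i-1}]$ and $[x_i,x_{i+1}]$ at distance $r$ from $x_i$ are at least $12\kappa$ apart. Then $d(x_0,x_m)\ge2r$, and $[x_0,x_m]$ lies within distance $4\kappa$ of $\bigcup_i[x_{i-1},x_i]$.
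\end{theorem}

\begin{proof}
The two points in the hypothesis have Gromov product at most $r-6\kappa$ at $x_i$. Two applications of $(2)$ give $(x_{i-1}|x_{i+1})_{x_i}\le r-4\kappa$. We show by induction that
$$
(x_0|x_{i+1})_{x_i}\le r-3\kappa,\qquad 0\le i<m. \eqno (3)
$$
This is clear for $i=0$. If it holds for $i-1$, then
$$
(x_0|x_{i-1})_{x_i}=d(x_{i-1},x_i)-(x_0|x_i)_{x_{i-1}}\ge r+3\kappa.
$$
So $(2)$ gives $r-4\kappa\ge\min\{r+3\kappa,(x_0|x_{i+1})_{x_i}\}-\kappa$, which is $(3)$. By $(3)$ the distances $d(x_0,x_i)$ increase with $i$. This proves the first assertion.

Let $y_i$ be the midpoint of $[x_i,x_{i+1}]$. Since $(x_0|y_i)_{x_i}\le(x_0|x_{i+1})_{x_i}$, inequality $(3)$ gives $(x_0|x_i)_{y_i}\ge3\kappa$. By symmetry $(x_m|x_{i+1})_{y_i}\ge3\kappa$. As $(x_i|x_{i+1})_{y_i}=0$, it follows from $(2)$ that $(x_0|x_m)_{y_i}\le2\kappa$. So $y_i$ is within distance $3\kappa$ of a point $y_i'\in[x_0,x_m]$.

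The segments joining consecutive points of the list $x_0,y_0',\ldots,y_{m-1}',x_m$ cover $[x_0,x_m]$. By convexity of the distance, each of them lies within distance $3\kappa$ of the corresponding segment for the list $x_0,y_0,\ldots,y_{m-1},x_m$. Those segments lie within distance $\kappa$ of the broken line.
\end{proof}

\section{From horoballs to balls}

Let $n=3$ or $4$. Let $\Gamma$ be generated by the reflections in the facets of a noncompact Coxeter simplex of finite volume in $\HH^n$. We call the images of this simplex {\em tiles}, their ideal vertices {\em cusps}, and the hyperplanes spanned by their facets {\em mirrors}.

Let ${\cal H}$ be a $\Gamma$-invariant packing of horoballs centered at cusps, and let $\delta$ be its density. After adding small horoballs, which only increases $\delta$, we may assume that every cusp carries one. Then a tile with the open horoballs removed is compact.

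When we work with a horoball $H\in{\cal H}$, we use upper half-space coordinates $(y,z)\in{\bf R}^{n-1}\times(0,\infty)$ in which $H=\{z\ge1\}$. The {\em depth} of a point of $H$ is $\log z$. Only vertical mirrors meet the interior of $H$, because otherwise $H$ would overlap its mirror image. The vertical mirrors are those of a cocompact Euclidean reflection group on $\partial H$. They fall into finitely many parallel families, whose normals span ${\bf R}^{n-1}$.

Put $C=C_0+6\kappa$ and $L=2\sinh(6\kappa)+2$, and fix a small $\varepsilon>0$. The constants in $O(\cdot)$ depend only on $\Gamma$ and ${\cal H}$. The symbol $o(1)$ refers to $r\to\infty$, with $\varepsilon$ and the choices of Step 1 fixed.

\medskip

\noindent{\bf Step 1:} {\em A sparse family of mirrors}.

We find a subgroup $\Gamma'\subset\Gamma$ of finite index and a $\Gamma'$-invariant set ${\cal M}$ of mirrors with the following properties. A tile is called {\em marked} if one of its facets lies in a member of ${\cal M}$.

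\smallskip

\noindent (i) $\Gamma'$ is torsion-free, and the stabilizer in $\Gamma'$ of each $H\in{\cal H}$ acts on $\partial H$ as a lattice of translations.

\noindent (ii) At every cusp, every parallel family of mirrors contains a member of ${\cal M}$.

\noindent (iii) At most a fraction $\varepsilon$ of the $\Gamma'$-orbits of tiles are marked.

\smallskip

In the basis of unit normals to the facets of the simplex, the matrices of $\Gamma\subset O(n,1)$ have entries in the ring of integers of a number field. By restriction of scalars $\Gamma\subset GL_N({\bf Z})$ for some $N$, and translations of horospheres are unipotent matrices. Let $\Gamma'$ be the kernel of reduction modulo a large prime $q$. If a root of unity $\zeta$ is an eigenvalue of an element of $\Gamma'$, then $(\zeta-1)/q$ is an algebraic integer with all conjugates of modulus less than $1$. So $\zeta=1$, and (i) follows.

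Color each mirror by the image of its reflection in $\Gamma/\Gamma'$. Select the colors independently with probability $p=\varepsilon/(2n+2)$, and let ${\cal M}$ consist of the mirrors of the selected colors. This set is $\Gamma'$-invariant. By Markov's inequality, (iii) holds with probability at least $1/2$.

A parallel family contains the mirrors of the reflections $\tau^j\sigma$, $j\in{\bf Z}$, where $\sigma$ is a reflection and $\tau\ne1$ is unipotent. There are finitely many families up to $\Gamma$. So for large $q$ each such $\tau$ has order at least $q$ modulo $q$, and each family has at least $q$ colors. The number of $\Gamma'$-orbits of families is $O(q^{N^2})$. Hence (ii) fails with probability $O(q^{N^2}(1-p)^q)$, which is less than $1/2$ for large $q$. We fix $q$ and ${\cal M}$ satisfying (i)--(iii).

\medskip

\noindent{\bf Step 2:} {\em Cells and sockets}.

Put $V=\vol(\Gamma'\bs\HH^n)$. By (iii) there are $O(\varepsilon V)$ orbits of marked tiles. The mirrors in ${\cal M}$ cut $\HH^n$ into closed convex {\em cells}. By (i) and (ii), the vertical ones cut each horosphere $\partial H$ into compact convex polytopes. For each such polytope $\Pi$ there is a unique cell $Q$ with
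$$
\Pi\times[1,\infty)\subset Q\subset\Pi\times(0,\infty). \eqno (4)
$$
We call the pair $s=(H,\Pi)$ a {\em socket} of $Q$, and we write $H=H_s$, $\Pi=\Pi_s$.

Different sockets of a cell have different horoballs. Every horoball whose interior meets a cell belongs to one of its sockets. By (i), $\Gamma'$ acts freely on the sockets, with finitely many orbits. Let $S$ be a set of representatives. The part of a horoball above $\Pi$ has volume $\area(\Pi)/(n-1)$, so
$$
A:=\sum_{s\in S}\area\Pi_s=(n-1)\,\delta V. \eqno (5)
$$

For a cell $Q$, let $\Gamma'_Q$ be its stabilizer in $\Gamma'$. Let $Q^*$ be obtained from $N_C(Q)$ by removing the open horoballs of the sockets of $Q$. We claim that
$$
\sum_Q\vol(\Gamma'_Q\bs Q^*)\le(1-\delta+O(\varepsilon))\,V, \eqno (18)
$$
where the sum is over the $\Gamma'$-orbits of cells.

The sets $Q^*\cap Q$ contribute exactly $(1-\delta)V$. Let $x\in Q^*\setminus Q$, and let $x'\in\partial Q$ be the point of $Q$ nearest to $x$. If $x'$ is inside a horoball, then its depth is at most $C$ and it lies on a vertical mirror of ${\cal M}$. In this case we move it down to the horosphere; by $(4)$ it stays in $\partial Q$. So in every case $x$ is within distance $2C$ of the compact part of a marked tile of $Q$. Each orbit of marked tiles thus accounts for volume $O(1)$, and $(18)$ follows.

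\medskip

\noindent{\bf Step 3:} {\em Placing the sockets on a sphere}.

We first move the polytopes of a horosphere $\partial H$ apart. Let $u_j$ be the unit normals of the parallel families. The members of ${\cal M}$ in the $j$-th family are given by $\langle y,u_j\rangle\in T_j$, where $T_j\subset{\bf R}$ is a periodic discrete set of density $\rho_j=O(1)$. Let $f_j$ be a step function that jumps by $1$ at each point of $T_j$. For a constant $K$ put
$$
\phi(y)=K\sum_j f_j(\langle y,u_j\rangle)\,u_j.
$$
This vector is constant inside each polytope, and we translate the polytope by it.

Suppose $y,y'$ are inside different polytopes. Then $(\phi(y)-\phi(y'))/K$ is a nonempty sum of vectors $\pm u_j$, each having positive inner product with $y-y'$. There are only finitely many sets of such vectors, and the convex hull of each set avoids $0$. So for a suitable $K=O(1)$ we have
$$
|y+\phi(y)-y'-\phi(y')|\ge|\phi(y)-\phi(y')|\ge L.
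$$
Thus the translated polytopes are at mutual distances at least $L$. They form a periodic arrangement, whose lattice is the image of the lattice in (i) under the map $I+K\sum_j\rho_ju_ju_j^{\top}$.

Let $A_H$ be the covolume of the lattice in (i). The new covolume is $A_H'=A_H+O(A_H\sum_j\rho_j)$. The number $A_H\sum_j\rho_j$ is the $(n-2)$-dimensional volume, per period, of the traces on $\partial H$ of the vertical members of ${\cal M}$. These traces lie in facets of marked tiles. Summing over the $\Gamma'$-orbits of horoballs, we get
$$
\sum_H A_H'=A+O(\varepsilon V)=(1+O(\varepsilon))A.
$$

Divide a very large Euclidean cube into slabs with volumes proportional to the numbers $A_H'$, and fill each slab with the corresponding arrangement. Discard the polytopes near the boundaries of the slabs, and a few more so that every $\Pi_s$, $s\in S$, occurs equally often. We obtain a fixed cube in which copies of the $\Pi_s$ cover a fraction $1-O(\varepsilon)$. They are at distance at least $L$ from one another and from the boundary.

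Now let $r$ be large. Choose points $p_s\in\Pi_s$ equivariantly under $\Gamma'$. In the coordinates of $H_s$ put $c_s=(p_s,e^r)$. The ball of radius $r$ about $c_s$ is
$$
B(s)=\{(y,z):|y-p_s|^2\le(z-1)(e^{2r}-z)\}\subset H_s. \eqno (6)
$$
Let $\Omega_s$ be the part of the lower half of the Euclidean sphere $\partial B(s)$ that lies over $\Pi_s$. It converges smoothly to $\Pi_s$ as $r\to\infty$.

Intrinsically, $\partial B_r$ is a round sphere of radius $\sinh r$. So all but a fraction $o(1)$ of it can be covered by nonoverlapping images of our cube, under maps that distort distances by a factor $1+o(1)$. The stabilizer of $o$ is transitive on the orthonormal frames of $\partial B_r$. Hence the image of each copy of $\Pi_s$ is within Hausdorff distance $o(1)$ of a set $g\Omega_s$, where $g\in G$ and $gc_s=o$.

In this way we get isometries $g_{a,s}$, where $1\le a\le k$ and $s\in S$, such that $g_{a,s}c_s=o$ and
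$$
1-O(\varepsilon)-o(1)\le\frac{kA}{\area\partial B_r}\le1+o(1). \eqno (7)
$$
We call the sets $g_{a,s}\Omega_s$ {\em patches}. Points of $\partial B_r$ at intrinsic distance $t$ are at distance $d$ in $\HH^n$, where $\sinh(d/2)=\sinh r\,\sin(t/(2\sinh r))$. So, by the choice of $L$, {\em distinct patches are at least $12\kappa$ apart} for large $r$.

We extend the notation to all sockets by putting $g_{a,\gamma s}=g_{a,s}\gamma^{-1}$ for $\gamma\in\Gamma'$. The patch $g_{a,s}\Omega_s$ depends only on $a$ and on the orbit of $s$.

\medskip

\noindent{\bf Step 4:} {\em The packing}.

Let $s\ne s'$ be sockets of a cell $Q$, and let $b$ be the largest diameter of the polytopes $\Pi$. The balls $B(s)$ and $B(s')$ lie in different horoballs, so $d(c_s,c_{s'})\ge2r$.

By $(4)$, the segment $[c_s,c_{s'}]$ lies in $Q$. In the coordinates of any socket of $Q$, its endpoints have heights at most $e^r$ and horizontal distance at most $b$. So the whole segment has height at most $e^r+b$. For large $r$ this has two consequences:
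$$
[c_s,c_{s'}]\ \mbox{ leaves }B(s)\mbox{ through }\Omega_s,\qquad [c_s,c_{s'}]\subset Q_r. \eqno (8)
$$
Here $Q_r$ is the set obtained from $Q$ by removing all points of depth greater than $r+1$. Note that $\Omega_s\subset Q_r$ as well.

Let $\Lambda$ be the group generated by all elements
$$
h=g_{a,s}\,g_{a,s'}^{-1},\qquad s\ne s'\mbox{ sockets of a common cell}.
$$
This set of generators is closed under inversion, and $[o,ho]=g_{a,s}[c_s,c_{s'}]$.

Write an element $\lambda\ne1$ of $\Lambda$ as a shortest product $h_1\cdots h_m$, where $h_i=g_{a_i,s_i}g_{a_i,s_i'}^{-1}$. Suppose that $a_i=a_{i+1}=a$ and $s_{i+1}=\gamma s_i'$ for some $\gamma\in\Gamma'$. Then
$$
h_ih_{i+1}=g_{a,s_i}\,g_{a,\gamma^{-1}s'_{i+1}}^{-1},
$$
and $\gamma^{-1}s_{i+1}'$ is a socket of the same cell as $s_i'$ and $s_i$. So the product could be shortened, a contradiction. Therefore the patches $g_{a_i,s_i'}\Omega_{s_i'}$ and $g_{a_{i+1},s_{i+1}}\Omega_{s_{i+1}}$ are distinct. By $(8)$, the segments $[o,h_i^{-1}o]$ and $[o,h_{i+1}o]$ leave $B_r$ through these two patches.

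Thus Theorem 4.1 applies to the points $x_i=h_1\cdots h_io$, and $d(o,\lambda o)\ge2r$. It follows that $\Lambda$ is discrete, that $\Lambda o$ is an $r$-packing, and that $U=\Lambda B_r$ satisfies $\vol(\Lambda\bs U)=\vol B_r$.

Let $\Sigma$ be the union of the $\Lambda$-images of the segments $[o,ho]$, over all generators $h$. Theorem 4.1 also gives $[\Lambda o]\subset N_{4\kappa}(\Sigma)$. A segment joining points of two balls lies within distance $2\kappa$ of the union of these balls and the segment joining their centers. Hence
$$
N_{C_0}([U])\subset Y:=N_C(U\cup\Sigma).
$$

\medskip

\noindent{\bf Step 5:} {\em The volume of $Y$}.

Let $E$ be the set of points of $B_{r+C}\setminus B_r$ whose radial projection to $\partial B_r$ lies in no patch. Since $\area\partial B_r=(n-1+o(1))\vol B_r$, inequality $(7)$ gives
$$
\vol E\le(O(\varepsilon)+o(1))\vol B_r.
$$
Every other point of $B_{r+C}\setminus B_r$ is within distance $C$ of a patch. Together with $(8)$, this shows that almost every point of $Y$ is $\Lambda$-equivalent to a point of $B_r$, of $E$, or of a set $g_{a,s}N_C(Q_r)$, where $s$ is a socket of $Q$.

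The set $N_C(Q_r)$ is covered by $Q^*$, by the balls $B(s')$ of the sockets $s'$ of $Q$, and by the sets
$$
F_{s'}=\big(N_C(Q_r)\cap H_{s'}\big)\setminus B(s').
$$
We estimate these three contributions.

For fixed $a$, all the isometries $g_{a,s}$ with $s$ a socket of $Q$ lie in one coset $\Lambda g$. They include $g_{a,s}\gamma^{-1}$ for all $\gamma\in\Gamma'_Q$. So the image of $g_{a,s}Q^*$ in $\Lambda\bs\HH^n$ depends only on $a$ and the orbit of $Q$, and its volume is at most $\vol(\Gamma'_Q\bs Q^*)$. By $(18)$, these sets contribute at most $k(1-\delta+O(\varepsilon))V$.

The ball $g_{a,s}B(s')=g_{a,s}g_{a,s'}^{-1}B_r$ is $\Lambda$-equivalent to $B_r$, so it contributes nothing new.

A point $(y,z)\in F_{s'}$ satisfies $1\le z\le e^{r+1+C}$ and, by $(4)$, $|y-p_{s'}|\le(b+\sinh C)z$. So for large $r$ formula $(6)$ gives
$$
\frac{z-1}{z^2}\le2(b+\sinh C)^2e^{-2r}.
$$
For $z\ge2$ the left side is at least $\frac12e^{-r-1-C}$, which is impossible for large $r$. Hence $z=1+o(1)$ and $\vol F_{s'}=o(1)$. The set $g_{a,s}F_{s'}$ is $\Lambda$-equivalent to $g_{a,s'}F_{s'}$, and there are $k|S|$ sets of the latter form. They contribute $k\cdot o(1)$.

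By $(5)$ and $(7)$ we have $kV\le(1+o(1))\vol(B_r)/\delta$. Adding up,
$$
\frac{\vol(\Lambda\bs Y)}{\vol B_r}\le1+\frac{1-\delta}{\delta}+O(\varepsilon)+o(1)=\frac1\delta+O(\varepsilon)+o(1).
$$
We apply Theorem 3.2, let $r\to\infty$, and then let $\varepsilon\to0$. This proves:

\begin{theorem}
Let $n=3$ or $4$. Suppose that a Coxeter simplex group of finite covolume in $\HH^n$ preserves a packing of horoballs, centered at its cusps, of density $\delta$. Then
$$
\liminf_{r\to\infty}\Delta_n(r)\ge\delta.
$$
\end{theorem}

\section{The sharp bound in three dimensions}

Theorem 5.1 applies to Example 2, and Theorem 2.1 gives the matching upper bound. We obtain our main result.

\begin{theorem}
$$
\lim_{r\to\infty}\Delta_3(r)=\sup_{r>0}\Delta_3(r)=\frac{\sqrt3}{2v}=0.85327\ldots,
$$
where $v$ is the volume of the regular ideal tetrahedron.
\end{theorem}

The packings in Theorem 3.2 are random. They can be made periodic by the argument that Bowen \cite{Bow} used in the plane. Let $\Gamma_1\subset G$ be the fundamental group of a closed hyperbolic 3-manifold that fibers over the circle. Bowen and Tucker-Drob \cite{BT} proved that $\Gamma_1$ has Kechris's property MD \cite{Kec}. We use the following consequence: {\em for every finite set $K$, every $\Gamma_1$-invariant probability measure on $K^{\Gamma_1}$ is a weak limit of invariant probability measures with finite support.}

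\begin{theorem}
For every $\varepsilon>0$ and all sufficiently large $r$ there is a closed hyperbolic 3-manifold in which disjoint embedded open balls of radius $r$ occupy a fraction at least $\sqrt3/(2v)-\varepsilon$ of the volume.
\end{theorem}

\begin{proof}
Fix $\eta>0$ and a finite set $F$ such that every point of $\HH^3$ is within distance $\eta$ of $\Gamma_1F$. Take a nearly optimal invariant random $(r+\eta)$-packing, and move each center to the nearest point of $\Gamma_1F$. Ties have probability zero. We get a $\Gamma_1$-invariant random subset of $\Gamma_1F$ which is an $r$-packing and has the same expected number of points per unit volume.

Approximate its law by an invariant measure with finite support. In each subset in the support, delete every point that has another point at distance less than $2r$. The probability that a given point of $F$ is present and survives depends continuously on the measure. So we obtain $r$-packings, invariant under subgroups of finite index in $\Gamma_1$, whose densities have supremum at least $\Delta_3(r+\eta)\vol B_r/\vol B_{r+\eta}$. By Theorem 6.1 this quantity tends to $e^{-2\eta}\sqrt3/(2v)$. It remains to take $\eta$ small.
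\end{proof}

\section{Lower bounds in all dimensions}

There are no compact right-angled polytopes in $\HH^n$ for $n\ge5$, so Section 3 does not apply there. In this section we use arithmetic groups instead.

\medskip

\noindent{\bf 7-A. A bound independent of the radius.}
Let $W$ now be an abstract, finitely generated right-angled Coxeter group. Its Cayley graph is the 1-skeleton of a CAT(0) cube complex of some finite dimension $t$. A set of vertices is {\em convex} if it contains every shortest path between two of its points. We need the following consequence of the work of Bergeron, Haglund and Wise on arithmetic lattices defined by quadratic forms.

\begin{theorem}[\cite{BHW,HW1,HW2}]
For every $n\ge2$ there is a torsion-free cocompact lattice $\Gamma\subset G$ that embeds in such a group $W$ and acts with finitely many orbits on a convex set $X\subset W$ containing $1$.
\end{theorem}

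The counting in the next proof is the quantitative form of Scott's argument that is used in the study of residual finiteness \cite{Pat,BHP}. The estimate for convex hulls is due to Haglund \cite{Hag}. We apply both to a whole ball.

\begin{theorem}
For every $n\ge2$ there is $c_n>0$ such that $\Delta_n(r)\ge c_n$ for all $r>0$. For $r\ge1$ there is even a closed hyperbolic $n$-manifold of volume at most $c_n^{-1}\vol B_r$ that contains an embedded open ball of radius $r$.
\end{theorem}

\begin{proof}
By $(1)$ we may assume that $r\ge1$. All constants below are independent of $r$. Choose $b$ so that every point of $\HH^n$ is within distance $b$ of $\Gamma o$, and put
$$
S=\{\gamma\in\Gamma:d(o,\gamma o)\le r+b\}.
$$
Then $|S|=O(\vol B_r)$. The orbit map extends to a quasi-isometry from $X$ to $\HH^n$. Balls in $\HH^n$ are convex, so by the Morse lemma every shortest path between two points of $S$ stays within a bounded distance $K$ of $S$.

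Let $Y$ be the convex hull of $S$ in $W$. Take $y\in Y$, a nearest point $s\in S$, and let $\ell>0$ be their distance. At most $t$ hyperplanes of the cube complex cross pairwise. So among the $\ell$ hyperplanes separating $y$ from $s$ there is a nested chain of length at least $\ell/t$. Since $y\in Y$, some $s'\in S$ lies on the same side as $y$ of the member of this chain nearest to $y$.

The median $m$ of $y,s,s'$ is then separated from $s$ by the whole chain. It lies on a shortest path from $y$ to $s$, so its distance from $y$ is at most $\ell-\ell/t$. It also lies on a shortest path from $s$ to $s'$, so its distance from $S$ is at most $K$. Hence $\ell\le tK$, and $|Y|=O(\vol B_r)$.

For $y\in Y$ and a standard generator $\sigma$ of $W$, put $y*\sigma=y\sigma$ if $y\sigma\in Y$, and $y*\sigma=y$ otherwise. This is an involution of $Y$. If two generators commute, then so do their involutions, because a convex set meets a square in a face. So we get a right action of $W$ on $Y$. The prefixes of a reduced word for $\gamma\in S$ lie in $Y$, and therefore $1*\gamma=\gamma$.

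The group $\Gamma'=\{\gamma\in\Gamma:1*\gamma=1\}$ has index at most $|Y|$ in $\Gamma$. Suppose that $\lambda\in\Gamma'$ and $d(o,\lambda o)<2r$. Choose $\gamma\in\Gamma$ with $\gamma o$ within distance $b$ of the midpoint of $[o,\lambda o]$. Then both $\gamma$ and $\lambda^{-1}\gamma$ lie in $S$, and
$$
\lambda^{-1}\gamma=1*(\lambda^{-1}\gamma)=1*\gamma=\gamma.
$$
So $\lambda=1$. Thus the open ball of radius $r$ embeds in $\Gamma'\bs\HH^n$, which has volume $O(\vol B_r)$.
\end{proof}

\medskip

\noindent{\bf 7-B. An explicit bound in high dimensions.}
The last proof gives no useful value of $c_n$. An explicit bound comes from a congruence condition, in the spirit of the systole estimate of Buser and Sarnak \cite{BS}.

\begin{theorem}
Let $n\ge8$, $r>0$, and $N=\lceil2\sinh^2r\rceil$. Then
$$
\Delta_n(r)\ge\frac14\,N^{-n/2}\vol B_r.
$$
\end{theorem}

\begin{proof}
Realize $\HH^n$ as the hyperboloid $x_0^2-N|x|^2=1$, $x_0>0$, where $x\in{\bf R}^n$, and take $o=(1,0)$. Let $P$ be the set of its integer points with $x_0\equiv1\pmod N$. For two points of $P$ at distance $d$ we have
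$$
\cosh d=x_0x_0'-N\langle x,x'\rangle\equiv1\pmod N.
$$
So distinct points satisfy $\cosh d\ge N+1\ge\cosh2r$, and $P$ is an $r$-packing.

The set $P$ is a finite union of orbits of a congruence subgroup of the integral orthogonal group, and this subgroup is a lattice \cite{BH}. By the asymptotic formula for lattice orbits in balls \cite{EM}, the density of $P$ is $\vol B_r\cdot\lim_{R\to\infty}|P\cap B_R|/\vol B_R$.

Let $\omega$ be the area of the unit sphere in ${\bf R}^n$. The points of $P$ with $x_0=Nk+1$ correspond to the solutions of $|x|^2=Nk^2+2k$. By Hardy's formula (see \cite{Gro}), the number of integer solutions of $|x|^2=m$ is
$$
\frac{\omega}{2}\,m^{n/2-1}\Big(1+\sum_{q\ge2}A_q(m)\Big)+O_n(m^{n/4}).
$$
Here $|A_q|\le q^{1-n/2}$ for odd $q$, $A_q=0$ for $q\equiv2\pmod4$, and $|A_q|\le(q/2)^{1-n/2}$ for $4\mid q$. For $n\ge8$ this gives $\sum_{q\ge2}|A_q|\le\zeta(3)-1<1/2$.

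Summing over $0\le k\le(\cosh R-1)/N$, we find, as $R\to\infty$,
$$
|P\cap B_R|\ge(1-o(1))\,\frac14\,N^{-n/2}\,\frac{\omega\cosh^{n-1}R}{n-1}.
$$
The last fraction is asymptotic to $\vol B_R$.
\end{proof}

Let us compare this with $(1)$. Let $v_n=\omega/n$ be the volume of the Euclidean unit ball. We have $\vol B_{2r}\ge v_n\sinh^n2r/\cosh2r$ and $N\le\cosh2r$. So the ratio of the two bounds is at least
$$
\frac{v_n}{4\cosh2r}\left(\frac{\sinh^22r}{\cosh2r}\right)^{n/2}.
$$
Since $v_n^{2/n}\sim2\pi e/n$, this exceeds $2.9^n$ for large $n$ and all $r\ge\frac12\log n$, and it grows like $e^{(n-2)r}$ with $r$. In this range the gain in \cite{FKLP} is of order $nr$.

\medskip

\noindent{\bf 7-C. The limiting densities.}
Kozma and Szirmai \cite{KS} found horoball packings of $\HH^4$ of density $0.71644\ldots$ that are invariant under Coxeter simplex groups. Theorem 5.1 applies to them. The table below collects the bounds on the limit points of $\Delta_n(r)$ as $r\to\infty$. The column $n=2$ is classical \cite{FT}, and the limits $d_n(\infty)$ of the simplex bound can be found in \cite{Kel}.

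\begin{center}
\begin{tabular}{|c||c|c|c|c|}
\hline
$n$ & 2 & 3 & 4 & $\ge5$\\
\hline
Covering bound & 0 & 0 & 0 & 0\\
\hline
Lower bound & $3/\pi$ & $0.8532\ldots$ & $0.7164\ldots$ & $c_n>0$\\
\hline
Simplex bound & $3/\pi$ & $0.8532\ldots$ & $0.7304\ldots$ & $d_n(\infty)$\\
\hline
\end{tabular}
\end{center}

For $n=4$ the two bounds differ by about two percent. For $n\ge4$ we have not determined the limit, nor proved that it exists. The bound of Cohn and Zhao shows that $c_n$ must decay at least exponentially in $n$. We do not know whether one can take $c_n=2^{-O(n)}$.

\end{document}
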